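\documentclass[a4paper,11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{Definition}{Definition}
\newtheorem*{Remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\nt}{\nabla_{\tau}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Hess}{Hess}

\begin{document}

\title[The fractional Calder\'on problem without unique continuation]{The anisotropic fractional Calder\'on problem: recovering the geometry without unique continuation}
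\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The known solutions of the anisotropic fractional Calder\'on problem and of Gel'fand's inverse problem rest on unique continuation for the unknown operator. We show that the geometry can be recovered without this property. For $L=-\gamma^{-1}\dv_g\gamma\nabla_g$ on a smooth closed Riemannian manifold, measurements for $L^s$ on any open set determine the manifold up to isometry, even if the unknown coefficient $\gamma$ is only in $W^{1,1}$, in $H^{1/2}$, or in $C^\alpha$ with $\alpha>1/4$. The same holds for wave measurements, in the optimal time. The main step is a Holmgren--Tataru theorem that holds up to a subspace of density zero. It follows from a Carleman estimate that holds outside an explicitly bounded number of exceptional solutions.
\end{abstract}

\maketitle

\section{Introduction}

Calder\'on \cite{Cal} asked whether voltage and current measurements on the surface of a body determine its conductivity. In geometric terms the voltage solves
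\[
\dv_g(\gamma\nabla_g u)=0,
\]
where the Riemannian metric $g$ describes the anisotropy and $\gamma$ is a positive function. In dimensions $n\geq3$, uniqueness for smooth scalar conductivities goes back to \cite{SU}, and the smooth anisotropic problem was settled recently in \cite{OAI1}, see also \cite{CFKU}. For rough coefficients the picture changes. When $g$ is Euclidean and the whole boundary is accessible, a uniformly elliptic $\gamma$ is determined in $W^{1,2}$ and in $C^\alpha$ for $\alpha>\sqrt3-1$ \cite{CJLT}, but uniqueness fails in $L^\infty$ \cite{OAI2} and below $W^{1,2}$ \cite{NU}.

The fractional Calder\'on problem was introduced in \cite{GSU}. R\"uland and Salo \cite{RS} solved it, with logarithmic stability, for potentials in a space of Sobolev multipliers. Such rough potentials are accessible because unique continuation is needed only for the known operator $(-\Delta)^s$. The geometry is also Euclidean and known in the result of \cite{UZ} on bounded coefficients in the fractional conductivity equation.

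If the geometry is unknown, unique continuation is needed for the unknown operator itself. It was shown in \cite{FGKU} that local data for $(-\Delta_g)^s$ determine a smooth closed manifold, by a reduction to Gel'fand's inverse problem for the wave equation. That problem is solved by the boundary control method \cite{BK,HLOS}, which relies on Tataru's theorem \cite{Tat}. The method extends to metrics of Zygmund class $C^2_*$ \cite{AKKLT}, but it cannot go beyond the range of unique continuation. This property fails for anisotropic H\"older coefficients \cite{Pl}. For scalar H\"older coefficients, elliptic unique continuation has been proved down to the exponent $1/2$ \cite{Liu}.

In this article we recover an arbitrary smooth geometry in the presence of an unknown coefficient $\gamma$ that is much rougher. Let $(M,g)$ be a closed connected smooth Riemannian manifold of dimension $n\geq2$, with distance $d(\cdot,\cdot)$ and volume form $dV$.

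\begin{Definition}
A positive function $\gamma$ on $M$ is an \emph{admissible weight} if $\gamma,1/\gamma\in L^\infty(M)$ and, for some $1\leq p<4$,
\begin{equation}\label{eq:adm}
\liminf_{r\to0}\ r^{-n-1}\iint_{d(x,y)<r}|\gamma(x)-\gamma(y)|^p\,dV(x)\,dV(y)=0.
\end{equation}
\end{Definition}

Condition \eqref{eq:adm} holds for bounded functions in $W^{1,1}$, in $H^{1/2}$, more generally in $W^{1/p,p}$ with $p<4$, and in $C^\alpha$ with $\alpha>1/4$ (see Section \ref{sec:pre}).

Put $d\mu=\gamma\,dV$, and let $L=-\gamma^{-1}\dv_g\gamma\nabla_g$ be the self-adjoint operator on $L^2(M,\mu)$ given by the form $\int|\nabla_gu|^2\,d\mu$ on $H^1(M)$. For $0<s<1$ and an open set $W\subset M$, the measurements are given by the local source-to-solution map
\[
S_Wf=(L^{-s}f)|_W,\qquad f\in L^2(W),\quad \int f\,d\mu=0.
\]
Our first result is a global uniqueness theorem for the manifold and the metric.

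\begin{Theorem}\label{thm:frac}
Let $(M_j,g_j)$, $j=1,2$, be closed connected smooth Riemannian manifolds of dimension $n\geq2$, with admissible weights $\gamma_j$. Suppose that they contain a common nonempty open set $W$ on which $g_1=g_2$ and $\gamma_1=\gamma_2$. If $S_{1,W}=S_{2,W}$ for some $s\in(0,1)$, then there is an isometry $(M_1,g_1)\to(M_2,g_2)$ that is the identity on $W$.
\end{Theorem}

This follows from a finite time result for the acoustic equation $(\partial_t^2+L)u=0$. In that setting $g$ describes the anisotropic wave speed and $\gamma$ plays the role of the impedance. We write $1_W$ for multiplication by the characteristic function of $W$.

\begin{Theorem}\label{thm:wave}
Let $M_j,g_j,\gamma_j,W$ be as in Theorem \ref{thm:frac}, and let $T>0$. If
\begin{equation}\label{eq:wavedata}
1_W\cos(t\sqrt{L_1})1_W=1_W\cos(t\sqrt{L_2})1_W,\qquad |t|<2T,
\end{equation}
then there is a Riemannian isometry from $\{x\in M_1: d_1(x,W)<T\}$ onto $\{x\in M_2:d_2(x,W)<T\}$ that is the identity on $W$.
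\end{Theorem}

\begin{Remark}
No assumption is made on the topology or on the geodesic flow, and the region in Theorem \ref{thm:wave} is optimal by finite speed of propagation. Formally $L$ is conjugate to $-\Delta_g+\gamma^{-1/2}\Delta_g\gamma^{1/2}$, so the unknown weight corresponds to a potential with almost $-7/4$ derivatives. The multiplier spaces of \cite{RS} allow $-1$ derivative for a second order operator.

The theorems have limits that we do not overcome. They recover the manifold and the metric, but not the weight. The metric itself is assumed to be smooth. Condition \eqref{eq:adm} excludes jumps across hypersurfaces, and we do not know whether the exponent $1/4$ is optimal.
\end{Remark}

The boundary control method uses approximate controllability: the waves sent from an open set are dense in $L^2$ of their domain of influence. We replace this by the statement that these waves have full density in the sense of Weyl's law.

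\begin{Theorem}\label{thm:weyl}
Let $\gamma$ be an admissible weight on $(M,g)$. Given nonempty open sets $V_1,\dots,V_m\subset M$ and $r_1,\dots,r_m>0$, put
\[
E=\bigcup_i\{x:d(x,V_i)<r_i\},\qquad
\cR=\overline{\mathrm{span}}\,\{\cos(t\sqrt L)f: f\in L^2(V_i),\ |t|<r_i,\ 1\leq i\leq m\}.
\]
Let $P_{\cR}$ be the orthogonal projection onto $\cR$. Then
\[
\limsup_{h\to0}\,(4\pi h)^{n/2}\tr(P_{\cR}e^{-hL})=\Vol_g(E).
\]
\end{Theorem}

The left hand side can be computed from the measurements. Thus the data give the Riemannian volumes of domains of influence, and these determine the distance functions. The last idea is due to Oksanen \cite{Oks}, who obtained the volumes from approximate controllability.

Theorem \ref{thm:weyl} rests on an elliptic estimate. Let $X\subset\R^d$ be a bounded open set, and let $A$ be a smooth, symmetric, positive definite matrix function near $\overline X$. A smooth real function $\phi$ is called a \emph{Carleman weight} at a point if $d\phi\neq0$ there and
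\begin{equation}\label{eq:weight}
\Hess\phi(e,e)+\Hess\phi(e',e')<0\quad\text{for $e=\nabla\phi/|\nabla\phi|$ and all unit vectors $e'\perp e$}.
\end{equation}
Here any Riemannian metric conformal to $A^{-1}$ may be used. This is H\"ormander's condition for the weight $e^{-\tau\phi}$. We write $\nt U=(\tau U,\nabla U)$.

\begin{Theorem}\label{thm:carl}
Let $d\geq3$ and $2\leq p<4$. Let $\gamma$ be measurable and bounded between positive constants near $\overline X$, and put
\[
\omega(\tau)=\sup_{|h|\leq1/\tau}\int_X|\gamma(x+h)-\gamma(x)|^p\,dx.
\]
Let $\phi$ be a Carleman weight on $\overline X$, let $K\subset X$ be compact, and let $\eps>0$. There are $C,\tau_0$ with the following property. For each $\tau\geq\tau_0$ there are a vector $y\in\R^d$ with $|y|\leq\eps$ and a subspace of
$\{U\in H^1(X):\dv(\gamma A\nabla U)=0\}$, of codimension at most $C\tau^d\omega(\tau)$, on which
\[
\norm{e^{-\tau(\phi+y\cdot x)}\nt U}_{L^2(K)}\leq\eps\norm{e^{-\tau(\phi+y\cdot x)}\nt U}_{L^2(X)}.
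\]
\end{Theorem}

An elliptic equation has about $\tau^{d-1}$ independent solutions of frequency $\tau$. The exceptional ones are therefore negligible when $\omega(\tau)=o(1/\tau)$, which explains \eqref{eq:adm}.

\begin{Remark}
The proof of Theorem \ref{thm:carl} uses the Liouville transform with a mollified coefficient \cite{PPU}, and the norms and the averaging of \cite{HT}. The closest earlier work is \cite{CJLT}, where averaged Schatten norms and partial inverses are used with linear phases in the Euclidean problem with full data. We use such bounds on balls of radius $\tau^{-1/2}$, which allows arbitrary metrics and weight functions. The passage from the wave equation to an elliptic equation is due to Robbiano \cite{Rob}. To reach the sharp speed we add an argument in the spirit of Kashiwara's watermelon theorem (cf.\ \cite{DKSU}), and we lower the frequency parameter at each step as in \cite{BKL,LL}.
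\end{Remark}

The article is organized as follows. Section \ref{sec:pre} collects facts on $L$ and reduces the fractional problem to the wave equation. Theorem \ref{thm:carl} is proved in Section \ref{sec:carl}. In Section \ref{sec:prop} we propagate smallness for most waves up to the light cone, and Theorem \ref{thm:weyl} is deduced in Section \ref{sec:weyl}. Section \ref{sec:inv} contains the proofs of Theorems \ref{thm:frac} and \ref{thm:wave}.

\section{Preliminaries}\label{sec:pre}

\subsection{Admissible weights}

For $1<p<4$, the expression in \eqref{eq:adm} is bounded by the part of the Slobodeckij integral of $W^{1/p,p}$ over $\{d(x,y)<r\}$. It therefore tends to zero for $\gamma\in W^{1/p,p}$, and this space contains $C^\alpha$ if $\alpha p>1$. If $\gamma\in W^{1,1}\cap L^\infty$, write $\gamma=\gamma'+\gamma''$ with $\gamma'$ smooth and $\gamma''$ small in $W^{1,1}$. Then
\[
|\gamma(x)-\gamma(y)|^2\leq C|\gamma'(x)-\gamma'(y)|^2+C|\gamma''(x)-\gamma''(y)|
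\]
with $C$ depending only on $\norm\gamma_\infty$, and \eqref{eq:adm} follows with $p=2$.

Since $\gamma$ is bounded, we may always assume $2\leq p<4$. Fix a sequence $\tau_k\to\infty$ such that the limit in \eqref{eq:adm} is attained along $r=1/\tau_k$. For any compact subset $K$ of a coordinate chart and any $\delta>0$ we then have
\begin{equation}\label{eq:modulus}
\sup_{|h|\leq1/(\delta\tau_k)}\int_K|\gamma(x+h)-\gamma(x)|^p\,dx=o(1/\tau_k).
\end{equation}
For $|h|\leq c/\tau_k$ with $c$ small, this follows by comparing both values with $\gamma(y)$ and averaging over $|y-x|<c/\tau_k$. A general $h$ is a sum of boundedly many such steps.

\subsection{Heat and wave operators}

We use two standard facts, both valid whenever $\gamma^{\pm1}\in L^\infty$. First, $\cos(t\sqrt L)$ enlarges supports by at most $|t|$ in the distance of $g$ \cite{Sik}. Second, the kernel $p_h(x,y)$ of $e^{-hL}$ with respect to $\mu$ satisfies
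\begin{equation}\label{eq:gauss}
0\leq p_h(x,y)\leq Ch^{-n/2}e^{-d(x,y)^2/Ch},\qquad 0<h\leq1,
\end{equation}
and solutions of the heat equation satisfy the scale invariant H\"older estimates of Nash and Moser \cite{SC}. In particular $\tr e^{-hL}\leq Ch^{-n/2}$ for $h\leq1$.

\begin{Lemma}\label{lem:weyl}
For every measurable $E\subset M$, one has $(4\pi h)^{n/2}\tr(1_Ee^{-hL})\to\Vol_g(E)$ as $h\to0$.
\end{Lemma}

\begin{proof}
Let $x$ be a Lebesgue point of $\gamma$, and put $q_h(t,y)=h^{n/2}p_{ht}(x,\exp_x(\sqrt h\,y))$. These functions solve divergence form heat equations whose coefficients converge boundedly and in $L^1_{\rm loc}$ to those of $\gamma(x)(\partial_t-\Delta)$. By \eqref{eq:gauss} and the H\"older and energy estimates, every sequence $h\to0$ has a subsequence along which $q_h$ converges locally uniformly in $t>0$, with weakly convergent gradients. The limit $q$ solves the Euclidean heat equation, has a Gaussian bound, and satisfies $\gamma(x)\int q(t,y)\,dy=1$. Hence $\gamma(x)q$ is the Euclidean heat kernel, and $(4\pi h)^{n/2}\gamma(x)p_h(x,x)\to1$. Now integrate over $E$ by dominated convergence.
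\end{proof}

\subsection{Reduction to the wave equation}

The next argument is that of \cite{FGKU}, with test functions adapted to the rough weight.

\begin{Lemma}\label{lem:red}
Under the assumptions of Theorem \ref{thm:frac}, the identity \eqref{eq:wavedata} holds for all $t\in\R$.
\end{Lemma}

\begin{proof}
Let $f,f'\in L^2(W)$ have disjoint compact supports in $W$. For $\chi\in C_c^\infty(-\eps,\eps)$ put $f_\chi=\int\chi(t)\cos(t\sqrt{L_1})f\,dt$. If $\eps$ is small, the functions $L_1^lf_\chi=(-1)^lf_{\chi^{(2l)}}$, $l\geq0$, are supported in a fixed compact subset of $W\setminus\supp f'$. The coefficients agree in $W$, so $L_1^lf_\chi=L_2^lf_\chi$. For $l\geq1$ these functions have mean zero.

Let $m(t)=(e^{-tL_1}f_\chi-e^{-tL_2}f_\chi,f')_{L^2(W)}$. The formula $\Gamma(s)L^{-s}=\int_0^\infty e^{-tL}t^{s-1}dt$ on functions of mean zero gives
\[
\int_0^\infty m^{(l)}(t)\,t^{s-1}\,dt=0,\qquad l\geq1.
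\]
By \eqref{eq:gauss}, $m$ and its derivatives are $O(e^{-c/t})$ at zero, and they are bounded at infinity. Integrating by parts $l$ times and putting $t=1/y$, we find that all moments of $y^{-s}m(1/y)$ on $(0,\infty)$ vanish. This function is integrable and decays exponentially, so $m=0$. Letting $\chi$ tend to the Dirac mass shows that the heat kernels agree on $W\times W$ off the diagonal, and then everywhere on $W\times W$ by continuity. By uniqueness of the Laplace transform the spectral measures of $L_1$ and $L_2$ agree on $L^2(W)$.
\end{proof}

\section{A Carleman estimate modulo finite rank}\label{sec:carl}

In this section we prove Theorem \ref{thm:carl}. We show that on a ball of radius $\tau^{-1/2}$, all but a few solutions of the rough equation are close to approximate solutions of the smooth equation. We then glue these approximations together and apply the usual Carleman estimate.

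For $f=(f_0,f')$ we write $\nt^tf=\tau f_0-\dv f'$. The symbol $\norm\cdot$ denotes the $L^2(\R^d)$ norm, and $\norm\cdot_{S_p}$ is the Schatten norm.

\subsection{Averaged Schatten bounds}

Fix $R,\Lambda\geq1$ and a constant positive definite matrix $A_0$. For $\eta\in\R^d$ with $|\eta|\leq R$, put
\[
P_\eta(\xi)=A_0(\xi-i\tau\eta)\cdot(\xi-i\tau\eta),\qquad m_\eta(\xi)=|P_\eta(\xi)|+\tau^{3/2}.
\]
Let $\Pi$ be the Fourier projection onto $\{|\xi|\leq\Lambda\tau\}$, and let $G_\eta$ be the Fourier multiplier $\tau^2m_\eta^{-1}\Pi$.

\begin{Lemma}\label{lem:schatten}
Let $2\leq p<4$. For a function $\beta$ and a vector field $f$ in $L^p(\R^d)$,
\begin{align}
\int_{|\eta|\leq R}\norm{\beta G_\eta^{1/2}}_{S_p}^p\,d\eta&\leq C\tau^d\norm\beta_{L^p}^p,\label{eq:S1}\\
\int_{|\eta|\leq R}\norm{G_\eta^{1/2}(\tau^{-1}\dv f)G_\eta^{1/2}}_{S_p}^p\,d\eta&\leq C\tau^d\norm f_{L^p}^p.\label{eq:S2}
\end{align}
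Here $\beta$ and $\dv f$ act by multiplication, and $C$ is locally uniform in $A_0$.
\end{Lemma}

\begin{proof}
\emph{Step 1: An integral.} Let $a=p/2<2$, let $\mathcal B\subset\C^d$ be bounded, and write $\zeta^2=\sum\zeta_j^2$. We claim that for $k\in\R^d\setminus0$,
\begin{equation}\label{eq:int}
\int_{\mathcal B}|\zeta^2|^{-a}\,d\zeta\leq C,\qquad
\int_{\mathcal B}|\zeta^2|^{-a}|(\zeta+k)^2|^{-a}\,d\zeta\leq C|k|^{-a}.
\end{equation}
We may assume $k=\kappa e_1$. The image of Lebesgue measure on a bounded subset of $\C^2$ under $\zeta_2^2+\zeta_3^2=(\zeta_2+i\zeta_3)(\zeta_2-i\zeta_3)$ has a compactly supported density with at most a logarithmic singularity. Since $d\geq3$, the image of Lebesgue measure on $\mathcal B$ under $\zeta\mapsto(\zeta_1,w)=(\zeta_1,\zeta^2)$ therefore has a compactly supported density in $L^q(\C^2)$ for every $q<\infty$. Fix $a'\in(a,2)$. By H\"older's inequality the first integral in \eqref{eq:int} is finite, and the second is at most
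\[
C\Big(\iint_{|\zeta_1|,|w|\leq C}|w|^{-a'}|w+2\kappa\zeta_1+\kappa^2|^{-a'}\,d\zeta_1\,dw\Big)^{a/a'}\leq C\kappa^{-a}.
\]

\emph{Step 2: The Schatten bounds.} We apply \eqref{eq:int} with $\zeta=A_0^{1/2}(\xi/\tau-i\eta)$. The estimate \eqref{eq:S1} follows from the inequality $\norm{\beta\,\psi(D)}_{S_p}\leq C\norm\beta_{L^p}\norm\psi_{L^p}$, valid for $p\geq2$ \cite[Theorem 4.1]{Sim}.

In \eqref{eq:S2} we may replace $\tau^{-1}\dv f$ by $Jf=\tau^{-1}\dv\psi(D/\tau)f$, where $\psi\in C_c^\infty$ equals one for $|\xi|\leq2\Lambda$. The operator $J$ is uniformly bounded on $L^\infty$, and its symbol is $O(|k|/\tau)$ and supported in $|k|\leq C\tau$. Consider the analytic family
\[
T_z(f,\eta)=G_\eta^{zp/4}(Jf)\,G_\eta^{zp/4},\qquad 0\leq\operatorname{Re}z\leq1,
\]
with powers taken on the range of $\Pi$. For $\operatorname{Re}z=0$ its operator norm is at most $C\norm f_{L^\infty}$. For $\operatorname{Re}z=1$, \eqref{eq:int} gives
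\[
\int_{|\eta|\leq R}\norm{T_z}_{S_2}^2\,d\eta\leq C\tau^d\int_{|k|\leq C\tau}(|k|/\tau)^{2-a}|\hat f(k)|^2\,dk\leq C\tau^d\norm f^2.
\]
Complex interpolation at $z=2/p$ yields \eqref{eq:S2}.
\end{proof}

\subsection{Local approximation}

Let $\ell=\log\gamma$, and let $\rho\in C_c^\infty(B(0,1))$ be radial with integral one. The vector field
\[
\mathcal K(x)=\frac{x}{|S^{d-1}||x|^d}\int_{|y|>|x|}\rho(y)\,dy
\]
is odd, integrable and supported in the unit ball, and $\dv\mathcal K=\delta_0-\rho$. With $\rho_\tau=\tau^d\rho(\tau\,\cdot)$ and $\mathcal K_\tau=\tau^d\mathcal K(\tau\,\cdot)$, define
\[
H=\mathcal K_\tau*\ell,\qquad b=\ell-\rho_\tau*\ell=\tau^{-1}\dv H,\qquad F=(2\tau)^{-1}\nabla(\rho_\tau*\ell).
\]
Each is the convolution of $\ell$ with a measure of uniformly bounded variation and total mass zero, supported in $|x|\leq1/\tau$. So they are uniformly bounded, and
\begin{equation}\label{eq:small}
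\int_X(|H|+|b|+|F|)^p\,dx\leq C\omega(\tau).
\end{equation}

If $\dv(\gamma A\nabla U)=0$, put $\tilde U=e^{\rho_\tau*\ell/2}U$. Then $|\nt\tilde U|$ is pointwise comparable to $|\nt U|$. Moreover $(P+Q)\tilde U=0$, where $P=-\dv A\nabla$ and $Q$ is defined by
\begin{equation}\label{eq:form}
\langle(P+Q)u,\varphi\rangle=\int e^bA(\nabla u-\tau Fu)\cdot(\nabla\varphi-\tau F\varphi)\,dx.
\end{equation}

\begin{Lemma}\label{lem:local}
Let $\eps>0$ be small, $\tau\geq\eps^{-4}$, $r=\tau^{-1/2}$, and $B(x_0,3r)\subset X$. There is a measurable function $N\geq0$ with
\begin{equation}\label{eq:count}
\int_{|\eta|\leq R}N(\eta)\,d\eta\leq C\eps^{-p}\tau^d\int_{B(x_0,3r)}(|H|+|b|+|F|)^p\,dx
\end{equation}
such that the following holds for each $|\eta|\leq R$. For all solutions $U$ in a subspace of codimension at most $N(\eta)$, there are $Z$ and $f$ with $P(\tilde U-Z)=\nt^tf$ in $B(x_0,r)$ and
\[
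\norm{e^{-\tau\eta\cdot x}\nt Z}_{L^2(B(x_0,r))}+\tau^{1/2}\norm{e^{-\tau\eta\cdot x}f}_{L^2(B(x_0,r))}\leq C\eps\,\cE,
\]
where $\cE=\norm{e^{-\tau\eta\cdot x}\nt\tilde U}_{L^2(B(x_0,2r))}$. The constants do not depend on $\eps,\tau,x_0,\eta$.
\end{Lemma}

\begin{proof}
\emph{Step 1: Localization.} Take cutoffs $\chi_0,\chi_1$ at scale $r$, with $\chi_j=1$ on $B(x_0,(j+1)r)$ and $\supp\chi_j\subset B(x_0,(j+2)r)$. Put
\[
A_0=A(x_0),\qquad b_0=\tau^{-1}\dv(\chi_1H),\qquad F_0=\chi_1F,\qquad\beta=|b_0|+|F_0|.
\]
These functions are uniformly bounded. Define $P^0,Q^0$ on $\R^d$ as in \eqref{eq:form}, with $A_0,b_0,F_0$ in place of $A,b,F$. Let $P_\eta$ and $Q_\eta$ be their conjugates $e^{-\tau\eta\cdot x}(\cdot)e^{\tau\eta\cdot x}$. The symbol of $P_\eta$ is $P_\eta(\xi)$.

Let $v=\chi_0e^{-\tau\eta\cdot x}\tilde U$. On $B(x_0,2r)$ we have $b_0=b$, $F_0=F$ and $|A-A_0|+\tau^{-1}|\nabla\chi_0|\leq C\tau^{-1/2}$. Therefore
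\begin{equation}\label{eq:v}
(P_\eta+Q_\eta)v=\nt^te,\qquad\norm e\leq C\tau^{-1/2}\cE,\qquad\norm{\nt v}\leq C\cE.
\end{equation}

By \eqref{eq:form}, $Q_\eta=\nt^tw\nt$ for a matrix function $w$ with $|w|\leq C\beta$. The part of $\langle Q_\eta v,\varphi\rangle$ that is linear in $(b_0,F_0)$ equals
\[
\int b_0A_0(\nabla v+\tau\eta v)\cdot(\nabla\varphi-\tau\eta\varphi)-\tau A_0F_0\cdot\nabla(v\varphi)\,dx.
\]
Integrating the last term by parts gives a second representation $Q_\eta=\nt^t(w'+w'')\nt$. Here $|w''|\leq C\beta^2$, and the entries of $w'$ are linear combinations, with bounded constant coefficients, of $\tau^{-1}\dv(\chi_1H)$ and $\tau^{-1}\dv(A_0F_0)$.

\emph{Step 2: High frequencies.} Write $v'=\Pi v$ and $v''=v-v'$. Ellipticity gives
\[
\operatorname{Re}\langle(P_\eta+Q_\eta)v'',\overline{v''}\rangle\geq c\norm{\nabla v''}^2-C\tau^2\norm{v''}^2.
\]
Fix $\Lambda$ so large that the right side is at least $c'\norm{\nt v''}^2$, and that $m_\eta(\xi)$ is comparable to $|\xi|^2$ for $|\xi|\geq\Lambda\tau$. Since $\langle P_\eta v',\overline{v''}\rangle=0$, testing \eqref{eq:v} with $\overline{v''}$ yields
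\begin{equation}\label{eq:high}
\norm{\nt v''}\leq C\norm{\beta\nt v'}+C\tau^{-1/2}\cE.
\end{equation}

\emph{Step 3: The linear conditions.} Put $\norm u_\pm=\norm{m_\eta(D)^{\pm1/2}u}$. Then
\begin{equation}\label{eq:pm}
\norm{\nt u}\leq C\tau^{1/4}\norm u_+,\qquad\norm{\nt^tf}_-\leq C\tau^{1/4}\norm f,\qquad\norm{(1-\Pi)\nt^tf}_-\leq C\norm f.
\end{equation}
Also $\nt\Pi m_\eta^{-1/2}$ is the product of $G_\eta^{1/2}$ and a uniformly bounded multiplier. Define $h=\beta^{-1}(w''\nt v'+w\nt v'')$, with $h=0$ where $\beta=0$. Both $v$ and $h$ depend linearly on $U$.

An operator $T$ has norm at most $\eps$ on a subspace of codimension at most $\eps^{-p}\norm T_{S_p}^p$. We apply this to the operators of Lemma \ref{lem:schatten} and their adjoints. After imposing at most $N(\eta)$ linear conditions on $U$, where $N$ satisfies \eqref{eq:count}, we obtain
\[
\norm{\beta\nt v'}\leq\eps\norm v_+,\qquad\norm{\Pi\nt^tw'\nt v'}_-\leq\eps\norm v_+,\qquad\norm{\Pi\nt^t(\beta h)}_-\leq\norm h.
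\]
Now
\[
Q_\eta v=\Pi\nt^tw'\nt v'+\Pi\nt^t(\beta h)+(1-\Pi)\nt^tw\nt v,
\]
and $\norm h+\norm{\beta\nt v}\leq C\norm{\beta\nt v'}+C\norm{\nt v''}$. By \eqref{eq:high} and \eqref{eq:pm},
\[
\norm{Q_\eta v}_-+\norm{\beta\nt v}\leq C\eps\norm v_++C\tau^{-1/2}\cE.
\]
On the other hand, the definition of $m_\eta$ together with \eqref{eq:v} and \eqref{eq:pm} gives
\[
\norm v_+\leq\norm{P_\eta v}_-+\tau^{3/4}\norm v\leq\norm{Q_\eta v}_-+C\tau^{-1/4}\cE.
\]
For small $\eps$ and $\tau\geq\eps^{-4}$ we conclude that
\begin{equation}\label{eq:Qv}
\norm{Q_\eta v}_-+\norm{\beta\nt v}\leq C\eps\tau^{-1/4}\cE.
\end{equation}

\emph{Step 4: The corrector.} Define $Z=e^{\tau\eta\cdot x}z$ by
\[
\hat z=-\frac{\overline{P_\eta(\xi)}}{|P_\eta(\xi)|^2+\tau^3}\,\widehat{Q_\eta v}.
\]
Then $\norm z_+\leq C\norm{Q_\eta v}_-$ and $\norm{P_\eta z+Q_\eta v}\leq C\tau^{3/4}\norm{Q_\eta v}_-$. By \eqref{eq:pm} and \eqref{eq:Qv},
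\[
\norm{\nt z}\leq C\eps\cE,\qquad\tau^{-1}\norm{P_\eta z+Q_\eta v}\leq C\eps\tau^{-1/2}\cE.
\]
In $B(x_0,r)$ we have
\[
-P(\tilde U-Z)=(Q^0\tilde U+P^0Z)+(Q-Q^0)\tilde U+(P-P^0)Z.
\]
The three terms have the form $\nt^tf$, with $e^{-\tau\eta\cdot x}|f|$ bounded respectively by $\tau^{-1}|P_\eta z+Q_\eta v|$, by $Cr\beta|\nt v|$, and by $Cr|\nt z|$. Each has norm at most $C\eps\tau^{-1/2}\cE$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:carl}}

Write $\phi_y=\phi+y\cdot x$, and fix $\chi\in C_c^\infty(X)$ equal to one on $K$. We may assume that $\eps$ is small, so that $\phi_y$ satisfies \eqref{eq:weight} uniformly for $|y|\leq\eps$.

The classical Carleman estimate \cite[Chapter 3]{LLR} states that
\[
\norm{(\tau^2-\Delta)u}\leq C\tau^{1/2}\norm{e^{-\tau\phi_y}Pe^{\tau\phi_y}u}
\]
for large $\tau$ and $u$ supported in a fixed compact subset of $X$. Apply it to $\tilde\chi(\tau^2-\Delta)^{-1/2}(e^{-\tau\phi_y}V)$, where $\tilde\chi\in C_c^\infty(X)$ equals one near $\supp\chi$. The commutator with the conjugated operator is uniformly bounded on $L^2$ and can be absorbed. This gives the usual shifted estimate
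\begin{equation}\label{eq:carl}
\norm{e^{-\tau\phi_y}\nt V}\leq C\tau^{1/2}\norm{e^{-\tau\phi_y}f}\qquad\text{if }V\in H^1,\ \supp V\subset\supp\chi,\ PV=\nt^tf.
\end{equation}

Let $r=\tau^{-1/2}$. Choose a partition of unity $(\psi_j)$ near $\supp\chi$, at scale $r$, with $\supp\psi_j\subset B(x_j,r)$. We arrange that the balls $B(x_j,3r)$ lie in $X$ and have bounded overlap. Apply Lemma \ref{lem:local} at $x_j$ with $\eta_j=\nabla\phi(x_j)+y$ and $R=1+\sup|\nabla\phi|$. By \eqref{eq:count} and \eqref{eq:small},
\[
\int_{|y|\leq\eps}\sum_jN_j(\nabla\phi(x_j)+y)\,dy\leq C\eps^{-p}\tau^d\omega(\tau).
\]
Thus for some $|y|\leq\eps$ the total number of linear conditions is at most $C_\eps\tau^d\omega(\tau)$. Let $U$ satisfy all of them, let $Z_j,f_j$ be given by the lemma, and put $V_0=\sum\psi_j(\tilde U-Z_j)$. Near $\supp\chi$,
\[
V_0=\tilde U-\sum\psi_jZ_j,\qquad PV_0=\sum\psi_j\nt^tf_j-\sum[P,\psi_j]Z_j.
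\]
We have $\tau^{-1}|[P,\psi_j]Z_j|\leq C\tau^{-1/2}|\nt Z_j|$ and $\tau^{-1}|[P,\chi]V_0|\leq C\tau^{-1}|\nt V_0|$. Since $\tau r^2=1$, the weight $e^{-\tau\phi_y}$ is comparable on $B(x_j,2r)$ to a constant multiple of $e^{-\tau\eta_j\cdot x}$. Summing the squares of the local estimates, we get $P(\chi V_0)=\nt^tf$ with
\[
\norm{e^{-\tau\phi_y}\nt(\chi V_0-\chi\tilde U)}+\tau^{1/2}\norm{e^{-\tau\phi_y}f}\leq C\eps\norm{e^{-\tau\phi_y}\nt\tilde U}_{L^2(X)}.
\]
Now \eqref{eq:carl} gives the theorem with $C\eps$ in place of $\eps$. As $C$ does not depend on $\eps$, this is enough. \qed

\section{Propagation of smallness}\label{sec:prop}

We return to the setting of Theorem \ref{thm:weyl}. Norms on subsets of $M$ are taken with respect to $\mu$. Put
\[
\cN=\cR^\perp=\{u\in L^2(M):\cos(t\sqrt L)u=0\text{ in }V_i\text{ for }|t|<r_i,\ 1\leq i\leq m\}.
\]
For smooth $\gamma$, Tataru's theorem says that every $u\in\cN$ vanishes in $E$. We will show that most elements of $\cN$ are small in $E$ after a frequency cutoff.

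Let $\tau_k$ be the sequence in \eqref{eq:modulus}. A sequence of subspaces $Y_k\subset\cN$ is called \emph{large} if the codimension of $Y_k$ in $\cN$ is $o(\tau_k^n)$. Finite intersections of large sequences are large. All estimates below are understood to hold for sufficiently large $k$.

\subsection{Quiet points}

For $\lambda>0$ and $z\in\C$, let
\[
\cG_\lambda u(z)=e^{-L/2\lambda}\cos(z\sqrt L)u.
\]
This is an even entire function of $z$ with values in $H^1(M)$. If $\lambda<\lambda_1\leq\infty$ and $1/\lambda'=1/\lambda-1/\lambda_1$, then
\begin{equation}\label{eq:semi}
\cG_\lambda u(z)=\sqrt{\frac{\lambda'}{2\pi}}\int_\R e^{-\lambda'(z-t)^2/2}\,\cG_{\lambda_1}u(t)\,dt,
\end{equation}
where $\cG_\infty u(t)=\cos(t\sqrt L)u$.

\begin{Definition}
A point of $M\times\R$ is \emph{quiet} if it has a neighbourhood $O\times I$ for which there are $\delta,c>0$ and a large sequence $Y_k$ with
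\begin{equation}\label{eq:quiet}
\norm{\cG_{\delta\tau_k}u(t)}_{L^2(O)}\leq e^{-c\tau_k}\norm u,\qquad t\in I,\ u\in Y_k.
\end{equation}
Let $\Theta(x)\in[0,\infty]$ be the supremum of all $\theta\geq0$ such that $(x,t)$ is quiet for $|t|<\theta$.
\end{Definition}

The quiet set is open and symmetric in $t$, so $\Theta$ is lower semicontinuous. By \eqref{eq:semi} with $\lambda_1=\infty$, we have $\Theta\geq r_i$ on $V_i$. The aim of this section is the following result.

\begin{Proposition}\label{prop:cone}
One has $\Theta>0$ on $E$.
\end{Proposition}

We first note that at a lower frequency, a wave behaves as if it vanished on the quiet set.

\begin{Lemma}\label{lem:profile}
Let $x_0\in M$, and let $\theta=0$ or $0<\theta<\Theta(x_0)$. There are a neighbourhood $O$ of $x_0$ and a large sequence $Y_k$ with the following property. Given $\eps>0$, for all sufficiently small $\delta>0$ and $\lambda=\delta\tau_k$,
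\[
\norm{\cG_\lambda u(t+i\sigma)}_{L^2(O)}\leq\exp\Big(\frac\lambda2\big(\sigma^2-(\theta-|t|)_+^2\big)+\eps\lambda\Big)\norm u,\qquad t\in\R,\ |\sigma|\leq1,\ u\in Y_k.
\]
\end{Lemma}

\begin{proof}
For $\theta=0$ use \eqref{eq:semi} with $\lambda_1=\infty$. Let $\theta>0$. By \eqref{eq:semi}, the estimate \eqref{eq:quiet} persists for any smaller $\delta$ if $I$ is slightly shrunk and $c$ is decreased. By compactness, \eqref{eq:quiet} therefore holds on some $O\times[-\theta,\theta]$ with a single value $\delta_1$. Now \eqref{eq:semi} with $\lambda_1=\delta_1\tau_k$ bounds the norm in question by
\[
e^{\lambda'\sigma^2/2}\big(e^{-c\tau_k}+e^{-\lambda'(\theta-|t|)_+^2/2}\big)\norm u.
\]
For small $\delta$ we have $c\tau_k\geq\lambda\theta^2/2$ and $\lambda\leq\lambda'\leq(1+\eps)\lambda$.
\end{proof}

\subsection{A touching lemma}

On $M\times\R_\sigma$ we use the metric $g+d\sigma^2$.

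\begin{Lemma}\label{lem:touch}
Let $x_0\in M$, and suppose that $0\leq t_1<\Theta(x_0)<\infty$ or that $t_1=\Theta(x_0)=0$. Let $\varphi$ be smooth near $x_0$, with
\[
\varphi\geq-\tfrac12(\Theta-t_1)_+^2\quad\text{near $x_0$, and equality at $x_0$}.
\]
Then $\Phi(x,\sigma)=\varphi(x)+\sigma^2/2$ is not a Carleman weight at $(x_0,0)$.
\end{Lemma}

\begin{proof}
Suppose that it is. We will show that $(x_0,\theta_0)$ is quiet, where $\theta_0=\Theta(x_0)$. This contradicts the definition of $\Theta$.

\emph{Step 1: A gain at time $t_1$.} Take coordinates centred at $x_0$, and let $B_\rho$ denote balls about the origin in the variables $(x,\sigma)\in\R^{n+1}$. Choose $\kappa>0$ and $\rho_1\in(0,1/3)$ such that the hypothesis on $\varphi$ holds near $\{|x|\leq3\rho_1\}$ and
\[
\phi=\Phi+\kappa(|x|^2+\sigma^2)
\]
is a Carleman weight on $\overline B_{3\rho_1}$. Put $c_0=\kappa\rho_1^2/4$. Choose $\rho>0$ such that the cylinder $\{|x|\leq\rho,|\sigma|\leq\rho\}$ lies in $B_{\rho_1}$ and $\phi\leq\varphi(x_0)+c_0$ on it. We claim that for every sufficiently small $\delta$ there is a large sequence $Y_k$ such that, with $\lambda=\delta\tau_k$,
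\begin{equation}\label{eq:gain}
\norm{\cG_\lambda u(t_1+i\sigma)}_{L^2(|x|<\rho)}\leq e^{\lambda(\varphi(x_0)-c_0)}\norm u,\qquad|\sigma|\leq\rho,\ u\in Y_k.
\end{equation}

The function $U(x,\sigma)=\cG_\lambda u(t_1+i\sigma)(x)$ satisfies $\partial_\sigma^2U=LU$. This is the equation $\dv(\gamma A\nabla U)=0$ in dimension $d=n+1\geq3$, with $A=\sqrt{\det g}\,\operatorname{diag}(g^{-1},1)$. Let $\eps\in(0,1/2)$. At each point $x$ with $|x|\leq3\rho_1$ we can apply Lemma \ref{lem:profile} with a value $\theta$ for which $-\frac12(\theta-t_1)_+^2\leq\varphi(x)+\eps$. A finite cover gives, for small $\delta$ and on a large sequence of subspaces,
\[
\norm{e^{-\lambda\Phi}U}_{L^2(B_{3\rho_1})}\leq e^{4\eps\lambda}\norm u.
\]
Caccioppoli's inequality then gives $\norm{e^{-\lambda\Phi}\nabla_\lambda U}_{L^2(B_{2\rho_1})}\leq e^{5\eps\lambda}\norm u$.

Apply Theorem \ref{thm:carl} with $\tau=\lambda$, $X=B_{2\rho_1}$ and $K=\overline B_{\rho_1}$. By \eqref{eq:modulus}, it imposes at most $C\lambda^{n+1}\omega(\lambda)=o(\tau_k^n)$ linear conditions on $u$. Since $\phi\geq\Phi+4c_0$ outside $B_{\rho_1}$, we obtain on a large sequence
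\[
\norm{e^{-\lambda\phi_y}\nabla_\lambda U}_{L^2(B_{\rho_1})}\leq\norm{e^{-\lambda\phi_y}\nabla_\lambda U}_{L^2(B_{2\rho_1}\setminus B_{\rho_1})}\leq e^{\lambda(6\eps-4c_0)}\norm u.
\]
So the $H^1$ norm of $U$ on the cylinder is at most $e^{\lambda(\varphi(x_0)-3c_0+7\eps)}\norm u$. Taking $7\eps\leq c_0$ and using the trace inequality in $\sigma$ proves \eqref{eq:gain}.

\emph{Step 2: Moving the gain beyond $\theta_0$.} For $0<a\leq1$ consider the rectangle
\[
\mathcal Q=\{z=t+i\sigma:t_1\leq t\leq\theta_0+a,\ |\sigma|\leq\rho\}
\]
and, with $\nu=\pi/2\rho$, the harmonic functions
\[
h_0(z)=\tfrac12\big(\sigma^2-(t-\theta_0)^2\big),\qquad h_1(z)=\frac{\sinh\nu(\theta_0+a-t)}{\sinh\nu(\theta_0+a-t_1)}\cos\nu\sigma.
\]
There is $c_1>0$, independent of $a$, such that $h_1\geq c_1a$ on the real interval $[t_1,\theta_0+a/2]$. Choose $a$ and then $\eps'>0$ so that
\begin{equation}\label{eq:neg}
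a^2/2+\eps'-c_0c_1a<0.
\end{equation}

Apply Lemma \ref{lem:profile} at $x_0$, with $\theta$ close to $\theta_0$ (and $\theta=0$ if $\theta_0=0$). We obtain a neighbourhood $O\subset\{|x|<\rho\}$, a small $\delta$, and a large sequence $Y_k$ on which \eqref{eq:gain} also holds, with the following property. For each unit vector $u\in Y_k$, the subharmonic function $\Psi(z)=\lambda^{-1}\log\norm{\cG_\lambda u(z)}_{L^2(O)}$ satisfies
\[
\Psi-h_0\leq\tfrac12(t-\theta_0)_+^2+\eps'\leq a^2/2+\eps'\quad\text{in }\mathcal Q.
\]
Since $\varphi(x_0)=-\frac12(\theta_0-t_1)^2$, the estimate \eqref{eq:gain} gives $\Psi-h_0\leq-c_0$ on the left side of $\mathcal Q$. We have $h_1\leq1$ on that side and $h_1=0$ on the other three. By the maximum principle,
\[
\Psi\leq h_0+a^2/2+\eps'-c_0h_1\quad\text{in }\mathcal Q.
\]
As $h_0\leq0$ on the real axis, $\Psi$ is bounded on $[t_1,\theta_0+a/2]$ by the negative number \eqref{eq:neg}. If $t_1<\theta_0$, this interval is a neighbourhood of $\theta_0$. If $t_1=\theta_0=0$, we use that $\cG_\lambda u$ is even. In both cases $(x_0,\theta_0)$ is quiet.
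\end{proof}

\subsection{Proof of Proposition \ref{prop:cone}}

Let $\mathcal O$ be the open set $\{\Theta>0\}$.

\emph{Step 1: The slope of $\Theta$.} Suppose that a smooth function $\vartheta$ satisfies $\vartheta\leq\Theta$ near $x_0\in\mathcal O$, with equality at $x_0$. We claim that $|d\vartheta(x_0)|\leq1$. For small $a>0$ put $t_1=\Theta(x_0)-a$ and $\varphi=-\frac12(\vartheta-t_1)^2$. Then $\varphi$ satisfies the hypothesis of Lemma \ref{lem:touch}, and at $(x_0,0)$
\[
d\Phi=-a\,d\vartheta,\qquad\Hess\Phi=d\sigma^2-d\vartheta\otimes d\vartheta-a\Hess\vartheta.
\]
If $|d\vartheta(x_0)|>1$, the left side of \eqref{eq:weight} is at most $1-|d\vartheta(x_0)|^2+O(a)$. This is negative for small $a$, contrary to the lemma.

\emph{Step 2: A Lipschitz bound.} Let $\overline B(x',2\rho)\subset\mathcal O$, with $2\rho$ below the injectivity radius. Take $0<a<\Theta(x')$ and $\kappa>1$. Choose a smooth function $\zeta$ on $[0,2\rho]$ with $\zeta(r)=\kappa r$ for $r\leq\rho$, $\zeta'\geq\kappa$, and $\zeta(2\rho)>a$. The lower semicontinuous function
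\[
\Theta-a+\zeta(d(\cdot,x'))
\]
is positive at $x'$ and on $\partial B(x',2\rho)$. By Step 1 it cannot have a negative minimum at any other point of the ball. Letting $a\to\Theta(x')$ and $\kappa\to1$, we get $\Theta\geq\Theta(x')-d(\cdot,x')$ on $B(x',\rho)$. By subdividing a minimizing geodesic, the same inequality holds on every open ball about $x'$ that is contained in $\mathcal O$.

\emph{Step 3: Conclusion.} We may assume $\mathcal O\neq M$. Let $x'\in V_i$ and $\rho=d(x',M\setminus\mathcal O)>0$. It suffices to prove $\rho\geq r_i$. Otherwise Step 2 gives $\Theta\geq r_i-\rho>0$ on $B(x',\rho)$. Choose $x_0$ with $\Theta(x_0)=0$ and $d(x_0,x')=\rho$. Let $x_1$ be a point close to $x_0$ on a minimizing geodesic from $x'$ to $x_0$, and put $\psi=d(\cdot,x_1)-d(x_0,x_1)$. Then $\psi$ is smooth near $x_0$ with $|d\psi|=1$, and $\{\psi<0\}\subset B(x',\rho)$.

Let $\varphi=a\psi-\psi^2$ with $a>0$ small. Near $x_0$ we have $\varphi\geq0$ where $\psi\geq0$, and $\varphi\geq-\frac12(r_i-\rho)^2$ where $\psi<0$. So $\varphi$ satisfies the hypothesis of Lemma \ref{lem:touch} with $t_1=0$. At $(x_0,0)$ we have $d\Phi=a\,d\psi$, and the left side of \eqref{eq:weight} is at most $1-2+O(a)<0$. This contradicts the lemma. \qed

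\section{Proof of Theorem \ref{thm:weyl}}\label{sec:weyl}

Finite speed of propagation gives $\cR\subset L^2(E)$. Hence $\tr(P_{\cR}e^{-hL})\leq\tr(1_Ee^{-hL})$, and the upper bound follows from Lemma \ref{lem:weyl}.

For the lower bound let $K\subset E$ be compact. By Proposition \ref{prop:cone}, Lemma \ref{lem:profile} and a finite cover, there are $\delta,\rho,c>0$ and a large sequence $Y_k$ such that, with $\lambda=\delta\tau_k$,
\begin{equation}\label{eq:K}
\norm{\cG_\lambda u(i\sigma)}_{L^2(K)}\leq e^{-c\lambda}\norm u,\qquad|\sigma|\leq\rho,\ u\in Y_k.
\end{equation}
Put $h=h_k=R_k/\lambda^2$, where $R_k\to\infty$ so slowly that $h\lambda\to0$ and the codimension $N_k$ of $Y_k$ in $\cN$ is $o(h^{-n/2})$. With $v=1/\lambda-2h$, the spectral theorem gives
\[
e^{-hL}u=\frac1{\sqrt{2\pi v}}\int_\R e^{-\sigma^2/2v}\,\cG_\lambda u(i\sigma)\,d\sigma.
\]
The part $|\sigma|\leq\rho$ is estimated on $K$ by \eqref{eq:K}. The remaining part is a function of $\sqrt L$. Its value at $\xi\in\R$ is
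\[
\frac1{\sqrt{2\pi v}}\int_{|\sigma|>\rho}e^{-\sigma^2(1/v-\lambda)/2}\,e^{-\lambda(\sigma-\xi/\lambda)^2/2}\,d\sigma\leq(\lambda v)^{-1/2}e^{-R_k\rho^2},
\]
since $1/v-\lambda\geq2R_k$. As $\lambda v\to1$, the norm $\eps_k$ of $1_Ke^{-hL}$ on $Y_k$ tends to zero.

Let $s_j$ be the singular values of $1_Ke^{-hL}(1-P_{\cR})$. They satisfy $s_j\leq1$, $\sum s_j\leq\tr e^{-hL}\leq Ch^{-n/2}$, and $s_j\leq\eps_k$ for $j>N_k$. Consequently
\[
\norm{1_Ke^{-hL}(1-P_{\cR})}_{S_2}^2\leq N_k+C\eps_kh^{-n/2}=o(h^{-n/2}).
\]
Along the sequence $h=h_k$ it follows that
\[
\tr(P_{\cR}e^{-2hL})\geq\norm{1_Ke^{-hL}P_{\cR}}_{S_2}^2=\tr(1_Ke^{-2hL})-o(h^{-n/2}).
\]
By Lemma \ref{lem:weyl}, the upper limit in the theorem is at least $\Vol_g(K)$. Letting $K$ exhaust $E$ completes the proof. \qed

\section{Proofs of Theorems \ref{thm:frac} and \ref{thm:wave}}\label{sec:inv}

\begin{proof}[Proof of Theorem \ref{thm:wave}]
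\emph{Step 1: Volumes.} Let $z_1,\dots,z_m\in W$ and $0<r_i<T$. We claim that
\begin{equation}\label{eq:vol}
\Vol_{g_1}\Big(\bigcup_iB_{g_1}(z_i,r_i)\Big)=\Vol_{g_2}\Big(\bigcup_iB_{g_2}(z_i,r_i)\Big).
\end{equation}
For small $\eps>0$ the balls $V_i=B(z_i,\eps)$ lie in $W$ and are the same in both manifolds. Let $\cR_j\subset L^2(M_j)$ be the spaces of Theorem \ref{thm:weyl} for the sets $V_i$ and the times $r_i-\eps$. The corresponding sets $E$ are the unions in \eqref{eq:vol}.

By \eqref{eq:wavedata} and the product formula for cosines, the numbers
\[
\big(\cos(t\sqrt{L_j})\cos(t'\sqrt{L_j})f',\ \cos(t''\sqrt{L_j})f''\big)
\]
do not depend on $j$ when $f',f''\in L^2(W)$, $|t|<\eps$ and $|t'|,|t''|<T-\eps$. Thus $\cos(t'\sqrt{L_1})f'\mapsto\cos(t'\sqrt{L_2})f'$ extends to a unitary map $\cR_1\to\cR_2$, which intertwines the compressions of $\cos(t\sqrt{L_j})$ for $|t|<\eps$.

Choose $\chi\in C_c^\infty(-\eps,\eps)$ equal to one near zero. Then
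\[
e^{-hL_j}=(4\pi h)^{-1/2}\int\chi(t)e^{-t^2/4h}\cos(t\sqrt{L_j})\,dt+F_h(\sqrt{L_j}),
\]
where $F_h\to0$ in the Schwartz space as $h\to0$. The last operator therefore tends to zero in trace norm, and
\[
\tr(P_{\cR_1}e^{-hL_1})-\tr(P_{\cR_2}e^{-hL_2})\to0.
\]
Theorem \ref{thm:weyl} gives \eqref{eq:vol}. By monotone convergence it remains true for $0\leq r_i\leq T$.

\emph{Step 2: Distance functions.} Let $\nu_j$ be the image of $\Vol_{g_j}$ under the map
\[
M_j\ni x\mapsto\big(\min\{d_j(x,z_i),T\}\big)_{i=1}^m\in[0,T]^m.
\]
The support of $\nu_j$ is the range of this map. Add a point mass at $(T,\dots,T)$ to one of the two measures so that their total masses agree. By \eqref{eq:vol} they then agree on all sets $\prod_i[r_i,T]$, and hence are equal. So the two ranges coincide away from $(T,\dots,T)$.

Write $M_j^T=\{x\in M_j:d_j(x,W)<T\}$. Since the points $z_i$ were arbitrary and $M_2$ is compact, for each $x\in M_1^T$ there is $y\in M_2^T$ with
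\begin{equation}\label{eq:dist}
\min\{d_1(x,z),T\}=\min\{d_2(y,z),T\},\qquad z\in W.
\end{equation}
The same holds with the roles of the manifolds exchanged.

\emph{Step 3: The isometry.} This step is standard (cf.\ \cite{HLOS}), and we include it for completeness. Given $x_0\in M_1^T$, choose $z_0\in W$ outside the cut locus of $x_0$ with $0<d_1(x_0,z_0)<T$. Then $d_1$ is smooth near $(x_0,z_0)$. If $x$ is near $x_0$ and $y$ satisfies \eqref{eq:dist}, then $d_2(y,\cdot)=d_1(x,\cdot)$ near $z_0$. The gradient of a distance function, where it exists, determines the minimizing geodesic. Since $g_1=g_2$ at $z_0$, it follows that
\[
y=\exp^{g_2}_{z_0}\circ(\exp^{g_1}_{z_0})^{-1}(x).
\]
Thus $y=\Xi(x)$ is unique and depends smoothly on $x$. By symmetry $\Xi:M_1^T\to M_2^T$ is a diffeomorphism. Taking $z=x$ in \eqref{eq:dist} shows that it is the identity on $W$.

Finally, $d_1(x,z)=d_2(\Xi(x),z)$ near $(x_0,z_0)$. The differentials in $x$ of these functions at $x_0$ have unit length for both $g_1$ and $\Xi^*g_2$. As $z$ varies, they fill an open subset of the unit cosphere of $g_1$. Hence $g_1=\Xi^*g_2$ at $x_0$.
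\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:frac}]
By Lemma \ref{lem:red}, the identity \eqref{eq:wavedata} holds for every $T$. Apply Theorem \ref{thm:wave} with $T$ larger than both diameters.
\end{proof}

\end{document}
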